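\documentclass[11pt]{amsart}
\usepackage{fullpage,amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\PP}{\mathbb P}
\newcommand{\E}{\mathbb E}
\newcommand{\F}{\mathbb F_2}
\newcommand{\A}{\mathcal A}
\newcommand{\U}{\mathcal U}
\newcommand{\X}{\mathcal X}
\newcommand{\G}{\mathcal G}
\newcommand{\one}{\mathbf 1}

\title{Binary linear codes exceeding the Gilbert--Varshamov bound by a factor $n^{4/3-o(1)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we show that for every fixed relative distance in $(0,1/2)$ and every large length $n$ there is a binary \emph{linear} code whose size exceeds the Gilbert--Varshamov bound by a factor $n^{4/3-o(1)}$. The best published factor is of order $n$, which is the point where the words of a random linear code cease to be independent. To pass this point, we use random codes invariant under a $3$-group with only small abelian subgroups. Such codes carry two sources of limited independence, and a comparison of moments shows that the two orders of independence multiply.
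\end{abstract}

\maketitle

\section{Introduction}

A \emph{binary linear code} of length $n$ is a subspace of $\F^n$. The \emph{weight} $|x|$ of a word $x$ is the number of its non-zero coordinates, and the \emph{minimal distance} of a linear code is the least weight of a non-zero codeword. Write
$$
V(n,d):=\sum_{i=0}^{d-1}\binom ni .
$$
By the bound of Gilbert \cite{Gil} and Varshamov \cite{Var}, there is a linear code with minimal distance at least $d$ and size at least $2^n/V(n,d)$. We call $\Lambda=2^{k-n}V(n,d)$ the \emph{gain} of a code of dimension $k$ and distance at least $d$.

How large the gain can be when $d$ is proportional to $n$ is a basic question of coding theory. Over large fields of square order the corresponding gain can be exponential \cite{TVZ}; for binary codes this is open. Jiang and Vardy \cite{JV} obtained non-linear codes with gain of order $n$ (see \cite{VW} for other alphabets). Gaborit and Z\'emor \cite{GZ} reached the same order with linear double circulant codes, at rate $1/2$ and for special lengths. Hao, Huang, Livshyts and Tikhomirov \cite{HHLT} showed that a uniform random linear code has distance at least $d$ with probability very close to $e^{-\Lambda}$, and deduced a gain of order $\sqrt n$ at every rate; see also \cite{YZ1}. Recently, Yuan and Zhu \cite{YZ2} and Saglam \cite{Sag} raised the gain for linear codes to order $n$.

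There is a natural obstacle at order $n$. To detect an event of probability $e^{-\Lambda}$ by moments, one needs about $\Lambda$ of them, whereas no $n+1$ codewords are linearly independent. Our main statement passes this obstacle by a power of $n$.

\begin{thm}\label{main}
For any $\alpha\in(0,1)$ there is $C>0$ with the following property. For all sufficiently large $n$ and any integer $d\in[\alpha n,(1-\alpha)n/2]$, there is a binary linear code of length $n$, minimal distance at least $d$, and size at least
$$
n^{4/3}\,e^{-C\sqrt{\log n}}\;\frac{2^n}{V(n,d)}.
$$
\end{thm}

The gain is polynomial, so the asymptotic rate is unaffected. We treat only binary codes, and make no attempt to optimize $C$.

Let us describe the argument. As in \cite{GZ} (and, for lattices, \cite{Ven}), we impose a symmetry group $G$, so that light words come in orbits of size $|G|$. This alone does not remove the obstacle, since only about $m=n/|G|$ orbits can be independent. We therefore choose the code in two rounds. The first round determines which $G$-fixed vectors are forbidden, and makes this set about $m$-wise independent. The second round adjoins about $m$ random $G$-fixed generators. By repeated use of the Cauchy--Schwarz inequality, as in \cite{BNS,Gow,GT}, the two rounds together handle about $m^2$ orbits. The choice $m\approx n^{1/3}$ gives the gain $|G|m^2\approx n^{4/3}$.

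The Cauchy--Schwarz step requires the space of $G$-fixed vectors to have dimension $n^{1-o(1)}$. Thus $G$ must have many short orbits on the coordinates, and these tend to create light words fixed by subgroups. We avoid such words by using the groups of Ol'shanskii \cite{Ols}, together with a stability estimate for weight enumerators of ideals. Dependent configurations are treated by a variant of Schmidt's sieve \cite{Sch}.

The paper is organized as follows. Section~\ref{s:aux} contains the estimates for weight enumerators. In Section~\ref{s:ens} we define the random code and count its light words. Section~\ref{s:mom} gives the comparison of moments, and Section~\ref{s:fin} completes the proof.

Throughout, $\log$ is to the base $2$, $h_2$ is the binary entropy function, and $n$ is large. Positive constants $c,C$ may depend on $\alpha$ and change from line to line.

\section{Auxiliary results for balanced codes}\label{s:aux}

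Let $D\subset\F^{\Omega}$ be a linear code of dimension $k\ge1$ with coordinate functionals $\ell_i\in D^*$. For $S\subset\Omega$, let $\langle S\rangle$ be the span of $\{\ell_i: i\in S\}$. We call non-negative weights $(w_i)_{i\in\Omega}$ \emph{balanced} if $w(\Omega)=k$ and $w(S)\le\dim\langle S\rangle$ for all $S$. Any average of indicators of information sets is balanced. In particular, the constant weights $k/|\Omega|$ are balanced if $D$ is preserved by a transitive group.

Give each $i$ an independent exponential clock of rate $w_i$, and let $S_t$ be the set of coordinates whose clocks ring by time $t$. Put
$$
R_t:=\dim\langle S_t\rangle,\qquad \Delta_t:=R_t-w\{i:\ell_i\in\langle S_t\rangle\}.
$$
For balanced weights, $\Delta_t\geq0$. The next lemma refines a classical bound for balanced codes (see \cite{BM} and references therein). It starts from the relation between weights and ranks in \cite{Gre}.

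\begin{lem}\label{l:bal}
Let $\theta=e^{-t_*}\in(0,1)$ and let $w$ be balanced. For every coset $D'$ of $D$,
$$
\sum_{y\in D'}\theta^{\sum_i w_iy_i}\le\sum_{y\in D}\theta^{\sum_i w_iy_i}
\le(1+\theta)^k\,\E\exp\Big(-\theta\int_0^{t_*/2}\Delta_t\,dt\Big).
$$
The first inequality holds for arbitrary non-negative weights.
\end{lem}
\begin{proof}
The summand is the probability that $y$ vanishes on $S_{t_*}$. Hence the first sum is at most $\E\,2^{k-R_{t_*}}$, and the second equals it.

The Markov chain $\langle S_t\rangle$ jumps at rate $k-R_t+\Delta_t$. Let $\varphi(t)=1+e^{t-t_*}$, and let $\widetilde\PP$ be the law of the chain on $[0,t_*]$ when all rates are divided by $\varphi(t)$. If $t_1,t_2,\dots$ are the jump times, then
$$
\frac{d\widetilde\PP}{d\PP}=\prod_l\varphi(t_l)^{-1}\exp\int_0^{t_*}(k-R_t+\Delta_t)(1-1/\varphi)\,dt .
$$
Since $\varphi'/\varphi=1-1/\varphi$, following $\varphi(t)^{k-R_t}$ from $0$ to $t_*$ gives
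$$
2^{k-R_{t_*}}=(1+\theta)^k\prod_l\varphi(t_l)^{-1}\exp\int_0^{t_*}(k-R_t)(1-1/\varphi)\,dt .
$$
Thus $\E\,2^{k-R_{t_*}}=(1+\theta)^k\,\widetilde\E\exp(-\int_0^{t_*}\Delta_t(\varphi-1)\,dt/\varphi)$. The time change $dt/\varphi$ restores the original chain, and $1+\theta\le\varphi\le2$.
\end{proof}

Direct sums of repetition codes attain the value $(1+\theta)^k$. We next show that codes far from these do not. Suppose that a finite group $G$ acts on $\Omega$ on the right, preserving $D$ and $w$. Call $i,i'$ \emph{$\eta$-close} if the functionals $\ell_{ig}+\ell_{i'g}$, $g\in G$, span a space of dimension at most $\eta k$.

\begin{prop}\label{p:stab}
Let $w$ be balanced, let every $G$-orbit have weight at least $\rho k$, and let $\eta\in(0,1/2)$. Suppose that for each $i$ the coordinates $\eta$-close to $i$ have total weight at most $1-\eta$. Then
$$
\sum_{y\in D}\theta^{\sum_i w_iy_i}\le(1+\theta)^k\exp(-c\eta^{14}k).
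$$
Here $c>0$ depends on $\rho$ and is uniform for $\theta$ in compact subsets of $(0,1)$.
\end{prop}
\begin{proof}
Fix $i$ and let $P(t)=\PP\{\ell_i\in\langle S_t\rangle\}$. Since $\Delta_t\ge0$ and $\E R_t\le tk$, symmetry gives $P(t)\le t/\rho$. Let $\pi_{i'}=1-e^{-w_{i'}t}$, and let $p_{i'}$ be the probability that $i'$ is pivotal for this increasing event. Then
$$
P'(t)=\sum_{i'}w_{i'}(1-\pi_{i'})p_{i'}.
$$
If $i'$ is pivotal, then $\ell_i+\ell_{i'}\in\langle S_t\rangle$. Suppose that $i'$ is not $\eta$-close to $i$. The transitive family $(\ell_{ig}+\ell_{i'g})_g$ is balanced, so the proportion of its members in $\langle S_t\rangle$ is at most $R_t/(\eta k)$. By symmetry, $p_{i'}\le t/\eta$.

We now compare the variance with the first Fourier level, in the spirit of \cite{FKN}. The indicator $f$ of our event has biased Fourier coefficients satisfying (see \cite[Chapter 8]{OD})
$$
\sum_S|S|\widehat f(S)^2=\sum_{i'}\pi_{i'}(1-\pi_{i'})p_{i'},\qquad
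\widehat f(\{i'\})^2=\pi_{i'}(1-\pi_{i'})p_{i'}^2 .
$$
Therefore
$$
2P(1-P)\le\sum_{i'}\pi_{i'}(1-\pi_{i'})(p_{i'}+p_{i'}^2)\le(1+t/\eta)\,tP'+(1-\eta)t .
$$
For $t\le t_1:=c\eta^2$ this implies $tP'\ge2P-(1-\eta/2)t$. In other words, $(P(t)-(1-\eta/2)t)/t^2$ is non-decreasing on $(0,t_1]$, and so it is at most $1/(\rho t_1)$ there. It follows that $P(t)\le(1-\eta/4)t$ for $t\le t_0:=c\eta^3$; we take $t_0\le\min(1,t_*/2)$.

The jump rate of $R_t$ is at least $k-R_t$, so $\E R_t\ge k(1-e^{-t})$. Hence $\E\Delta_t\ge\eta tk/8$ for $t\le t_0$, and $\Gamma:=\int_0^{t_0}\Delta_t\,dt$ has mean at least $c\eta^7k$.

Write $\Gamma=\Gamma_1-\Gamma_2-kt_0$, where
$$
\Gamma_1=R_{t_0}+\int_0^{t_0}R_t\,dt,\qquad \Gamma_2=R_{t_0}-\int_0^{t_0}(k-R_t+\Delta_t)\,dt .
$$
The clock of $i$ changes $\Gamma_1$ by at most $2$, and rings before $t_0$ with probability at most $w_i$. So the Doob martingale of $\Gamma_1$ has increments bounded by $2$ and total conditional variance at most $4k$. The variable $\Gamma_2$ is a compensated counting process of intensity at most $k$. Thus both centered variables have moment generating functions at most $e^{4\lambda^2k}$ for $|\lambda|\le1/2$. By the Cauchy--Schwarz inequality,
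$$
\E e^{-\lambda\Gamma}\le\exp(-\lambda\E\Gamma+16\lambda^2k),\qquad 0\le\lambda\le1/4 .
$$
Take $\lambda=c\eta^7\le\theta$ and apply Lemma~\ref{l:bal}.
\end{proof}

Now let $G$ be a group of exponent $3$ and order $M\geq3$. The algebra $\A=\F[G]$ is semisimple. Its one-sided ideals are generated by idempotents, so there are at most $2^M$ on each side. Counting subspaces in each matrix component shows that at most $(2M)^p$ of them have dimension $p$, and likewise codimension $p$.

For a code $D$, put $W_D(\zeta)=\sum_{y\in D}\zeta^{|y|}$. A right ideal $I$ of dimension $p\ge1$ is a transitive code, so
\begin{equation}\label{e:W}
W_I(\theta^{p/M})\le(1+\theta)^p,\qquad 0<\theta\le1 .
\end{equation}
Taking $\theta=\omega/(1-\omega)$, we see that for $0<\omega\le1/2$
\begin{equation}\label{e:count}
\text{a coset of $I^m$ has at most $2^{mp\,h_2(\omega)}$ words of weight at most $\omega mM$.}
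\end{equation}
If instead $I$ has codimension $p\geq1$, then Poisson summation and \eqref{e:W} for the right ideal $I^\perp$ give, for $\theta=\delta/(1-\delta)<1$,
\begin{equation}\label{e:dual}
W_I(\theta)\le(1+\theta)^M\,2^{-p}\big(1+(1-2\delta)^{M/p}\big)^p .
\end{equation}

For a subgroup $H$, let $F_H$ be the right ideal of elements fixed by left multiplication by $H$. Its dimension is $M/|H|$.

\begin{cor}\label{c:ideal}
Let $I$ be a right ideal of dimension $p\ge1$ and let $\eta\in(0,1/2)$. Either $W_I(\theta^{p/M})\le(1+\theta)^p\exp(-c\eta^{14}p)$, or there is a subgroup $H$ with
$$
\dim(I+F_H)-\dim(I\cap F_H)\le4\eta p\log M .
$$
\end{cor}
\begin{proof}
The coordinates $i$ and $g^{-1}i$ are $\eta$-close exactly when $\dim(1+g)I\le\eta p$. Let $H$ be generated by all such $g$. At most $\log M$ of them suffice to generate it, so
\begin{equation}\label{e:fix}
M/|H|\ge\dim(I\cap F_H)\ge p-\eta p\log M .
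\end{equation}
If $|H|\le(1-\eta)M/p$, apply Proposition~\ref{p:stab}. Otherwise $\dim F_H\le(1+2\eta)p$, and the second alternative holds.
\end{proof}

\begin{cor}\label{c:pair}
Fix $\rho_0>0$. Let $b\in\A$ satisfy $\dim b\A=\rho M$ with $\rho\ge\rho_0$, and let $0<\eta\le\rho_0/(6\log M)$. If $\dim(b+g)\A>\eta M$ for all $g\in G$, then for every $z\in\A$
$$
\sum_{y\in\A}\theta^{(1-\rho/2)|y|+(\rho/2)|by+z|}\le(1+\theta)^M\exp(-c\eta^{14}M).
$$
\end{cor}
\begin{proof}
Consider $D=\{(y,by):y\in\A\}$. The first block is an information set, and another one has $\rho M$ coordinates in the second block. Averaging their translates shows that the weights $1-\rho/2$ and $\rho/2$ on the two blocks are balanced.

By assumption, coordinates in different blocks are not $\eta$-close. Neither are distinct coordinates in the first block, since $\dim(1+g)\A=2M/3$ for $g\ne1$. By the argument for \eqref{e:fix}, a coordinate in the second block is $\eta$-close to at most $6/(5\rho)$ coordinates, of total weight at most $3/5$. Now apply Proposition~\ref{p:stab}.
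\end{proof}

We finish with two elementary facts. For $w\in\F^l$, write $\|w\|=\min(|w|,l-|w|)$.

\begin{lem}\label{l:kr}
For $0<t<l$ and $\zeta=1-2\frac tl(1-\frac tl)$, we have
$\big|\sum_{|x|=t}(-1)^{w\cdot x}\big|\le(l+1)\binom lt\zeta^{\|w\|}$.
\end{lem}
\begin{proof}
Apply Cauchy's estimate to $(1-z)^{|w|}(1+z)^{l-|w|}$ on the circle of radius $r=t/(l-t)$. Use $|1-z^2|\le1+r^2=\zeta(1+r)^2$ and $r^{-t}(1+r)^l\le(l+1)\binom lt$.
\end{proof}

\begin{lem}\label{l:ext}
Let $\mathcal F$ be a family of subsets of a finite set, closed under taking subsets. Suppose that some set $B$ of size at most $R$ is not in $\mathcal F$. Then the number of members of $\mathcal F$ of size at most $R$ is at most $\sum2^{|A|}$, summed over the pairs $(A,o)$ with $A\in\mathcal F$, $|A|<2R$ and $A\cup\{o\}\notin\mathcal F$.
\end{lem}
\begin{proof}
Given a member of size at most $R$, add the elements of $B$ one at a time until the set leaves $\mathcal F$. This produces a pair $(A,o)$ in which $A$ contains the given member.
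\end{proof}

\section{Light words in random invariant codes}\label{s:ens}

The goal of this section is to define the random code and to estimate its light words. We use the parameters
$$
z=\lceil2\sqrt{\log_3n}\,\rceil,\quad Q=3^z,\quad N=Q^2,\quad
\gamma=Q^{-4},\quad\beta=Q^{-98},\quad\varepsilon=Q^{-100},\quad\sigma=Q^{-104}.
$$
Note that $Q=e^{O(\sqrt{\log n})}$ exceeds every fixed power of $\log n$. Let $j=2^s$ be the largest power of two not exceeding $n^{1/3}Q^{-116}$.

\medskip\noindent\textbf{The group.}
Let $Z=\mathbb F_3^z$, and let $E$ be a vector space over $\mathbb F_N$ such that $M:=Q|E|$ lies in $[n^{2/3},Nn^{2/3})$. A random alternating $\mathbb F_3$-bilinear map $\omega:E\times E\to Z$ vanishes on a given $z$-dimensional $\mathbb F_3$-subspace with probability $3^{-z\binom z2}$. There are fewer than $|E|^z\le3^{z\binom z2}$ such subspaces, so we can fix $\omega$ vanishing on none of them. Following \cite{Ols}, let $G=E\times Z$ with multiplication
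$$
(e,t)(e',t')=(e+e',\,t+t'+\omega(e,e')).
$$
This group has exponent $3$, and $Z$ is central. A subgroup meeting $Z$ trivially is abelian, and $\omega$ vanishes on its image in $E$. Hence
\begin{equation}\label{e:small}
H\cap Z=1\quad\Longrightarrow\quad|H|<Q .
\end{equation}
Write $\A=\A_0\oplus\A_1\oplus\A_2$ as an orthogonal sum of two-sided ideals, where $\A_0=F_G$ and $\A_0\oplus\A_1=F_Z$. Put $\A'=\A_1\oplus\A_2$. The algebra $\A_1$ is a product of copies of $\mathbb F_4$.

\medskip\noindent\textbf{The coordinates.}
Let $m=\lfloor(1-\varepsilon)n/M\rfloor$, so that $j\le2Q^{-114}m$ and $m\le M$. Write
$$
n=n_1+n_2+n_0,\qquad n_1=mM,\qquad n_2=aN,\qquad0\le n_0<N .
$$
Then $n_2\sim\varepsilon n$ and $a\sim Q^{-102}n$. The first $n_1$ coordinates form the left module $\A^m$, and the last $n_0$ are fixed by $G$. The remaining ones form $a$ \emph{short orbits} $E/P$, where $P$ is an $\mathbb F_N$-hyperplane. We use each hyperplane either $\ell$ or $\ell+1$ times; here $\ell=O(\varepsilon Qm)$.

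If $J_0$ is the number of hyperplanes, then each non-zero vector lies in $(J_0-1)/N$ of them. Therefore
\begin{equation}\label{e:design}
\text{each $g\notin Z$ acts trivially on $(a+O(M))/N$ short orbits.}
\end{equation}
Let $Y\subset\F^{n_2}$ consist of the vectors with even weight on each short orbit. Each non-trivial character of $E$ is trivial on exactly one hyperplane, so $Y$ is an $\A_1$-module with all multiplicities $\ell$ or $\ell+1$. Let $\U\subset\F^{n_2}$ consist of the vectors which are constant on each short orbit and have even total weight.

Put $n'=n_1+n_2$, $\delta=d/n'$, $\theta=\delta/(1-\delta)$ and $h=h_2(\delta)$. Then
\begin{equation}\label{e:Y}
\theta^{-d}(1+\theta)^{n'}=2^{hn'},\qquad
W_Y(\theta)=\Big(\frac{(1+\theta)^N+(1-\theta)^N}2\Big)^a\le2^{1-a}(1+\theta)^{n_2}.
\end{equation}

\medskip\noindent\textbf{The code.}
We choose a module $T=T'\oplus Y$ of even dimension, so that the numbers
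\begin{equation}\label{e:k}
k:=n'-m-a-\dim T+j,\quad\Lambda:=2^{k-n}V(n,d)\quad\text{satisfy}\quad 1\le\frac{10^5\Lambda}{Mj^2}\le4 .
\end{equation}
We take $T'$ to be the sum of $(\A')^r$, of $\A_1^{\lceil\beta m\rceil}$, and of at most $2Q$ further copies of each simple $\A_1$-module; these last copies adjust the dimension. Since $\log V(n,d)=hn'+O(N)$,
\begin{equation}\label{e:T}
\dim T=hn'-m-a+j+O(N),\qquad r=hm-\beta m/Q+O(\varepsilon m).
\end{equation}
In particular, $T$ embeds in the sum of at most $(1-c)m$ copies of $\A'$.

Let $\Phi=(\Phi',\phi):\A^m\to T'\oplus Y$ be a uniform random homomorphism of left $\A$-modules; it vanishes on $\A_0^m$. Independently, take uniform random linear maps
$$
\iota=(\iota_1,\iota_0):\F^j\to\A_0^m\times\F^{n_0},\qquad\psi:\F^j\to\U .
$$
Our code consists of the words
\begin{equation}\label{e:code}
\big(x+\iota_1(v),\ \phi(x)+\psi(v),\ \iota_0(v)\big),\qquad x\in(\A')^m\cap\ker\Phi',\quad v\in\F^j .
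\end{equation}
The pairs $(x,v)$ form a space of dimension at least $k$, and $\Lambda\ge n^{4/3}Q^{-233}$. To prove Theorem~\ref{main}, it suffices to find a realization in which every non-zero pair gives a word of weight at least $d$.

For a right ideal $I\subset\A'$, let $\mathcal N(I)$ be $2^{-\dim IT}$ times the largest number of words of weight less than $d$ in a coset of $I^m\times IY$ in $\F^{n'}$. Let $\mathcal N'(I)$ be $2^{-\dim IT'}$ times the corresponding number for cosets of $I^m$ in $\F^{n_1}$. Clearly $\mathcal N(I)\le\mathcal N'(I)$. The main statement of the section is

\begin{prop}\label{p:first}
Let $I\subset\A'$ be a right ideal of dimension $p$, and let $\bar p=M-1-p$. Then $\mathcal N(I)\le2^{-\sigma m\min(p,\bar p)}$. If $p\le\gamma M$, then $\mathcal N'(I)\le2^{-\sigma mp}$. Moreover, $\mathcal N(\A')\le2^{-0.9j}$.
\end{prop}
\begin{proof}
The case $p=0$ is trivial. For any $\xi>0$,
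\begin{equation}\label{e:tilt}
\mathcal N(I)\le2^{-\dim IT}\,\theta^{-\xi d}\,W_I(\theta^\xi)^m\,W_{IY}(\theta^\xi).
\end{equation}
First let $\bar p\le M/Q$. Take $\xi=1$ and use \eqref{e:dual}, \eqref{e:Y}, \eqref{e:T} and $\dim IT\ge\dim T-(1-c)m\bar p$. This gives $\log\mathcal N(I)\le-j+O(N)-cm\bar p$, as required.

Now let $\bar p>M/Q$. Put $\xi=p/M$ and $p_1=\dim(I\cap\A_1)$. Since $\dim IT'\ge rp+\beta mp_1$, the analogue of \eqref{e:tilt} for $\mathcal N'$ and \eqref{e:T} give
\begin{equation}\label{e:long}
\frac1m\log\mathcal N'(I)\le\log\frac{W_I(\theta^\xi)}{(1+\theta)^p}-\beta\Big(p_1-\frac pQ\Big)+C\varepsilon p .
\end{equation}
Apply Corollary~\ref{c:ideal} with $\eta=Q^{-7}$, so that $\eta^{14}=\beta$. In its first alternative, the right side of \eqref{e:long} is at most $-c\beta p$. Otherwise $I$ and some $F_H$ differ by at most $Q^{-6}p$ dimensions, and $H\ne1$ because $\bar p>M/Q$. Since $F_H\cap F_Z=F_{HZ}$,
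$$
p_1=\frac{|H\cap Z|}Q\,p+O(Q^{-6}p).
$$
If $H\cap Z\ne1$, then $p_1\ge2p/Q$, and by \eqref{e:W} the right side of \eqref{e:long} is at most $-\varepsilon p$.

It remains to consider $H\cap Z=1$. By \eqref{e:small} we have $p>M/(2Q)>\gamma M$, so only $\mathcal N(I)$ has to be estimated. The formula for $p_1$ gives
$$
\dim IT=rp+(\beta m+\ell)p_1+O(M)=\xi\dim T+O(\sigma n)=\xi(hn'-a)+O(\sigma n).
$$
Substitute this and \eqref{e:W} in \eqref{e:tilt}:
$$
\log\mathcal N(I)\le\log W_{IY}(\theta^\xi)-\xi n_2\log(1+\theta)+\xi a+O(\sigma n).
$$
We may replace $\xi$ by $1/|H|$ at a cost $O(Q^{-6}n_2)$. By the coset inequality in Lemma~\ref{l:bal}, we may also replace $IY$ by the space $Y^H$ of $H$-fixed vectors, at a cost $(\ell+1)Q^{-6}M$. Both costs are $O(\sigma n)$.

Suppose that $H$ acts on a short orbit with kernel of order $\kappa$. It then has $N\kappa/|H|\ge Q$ orbits there, each of odd size $|H|/\kappa$. The corresponding factor of $W_{Y^H}(\theta^{1/|H|})$ is therefore at most
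$$
\tfrac12(1+1/n)(1+\theta^{1/\kappa})^{N\kappa/|H|}.
$$
By strict monotonicity of power means,
$$
\kappa\log(1+\theta^{1/\kappa})\le\log(1+\theta)+(\kappa-1)-c\one_{\{\kappa>1\}}.
$$
By \eqref{e:design}, the sum of $N(\kappa-1)$ over the short orbits is $(|H|-1)(a+O(M))$, and the sum of $N\one_{\{\kappa>1\}}$ is at least $a-O(M)$. Consequently,
$$
\log\mathcal N(I)\le-a+\frac{(|H|-1)a}{|H|}-\frac{ca}{|H|}+\frac a{|H|}+O(\sigma n)\le-\frac{ca}Q+O(\sigma n).
$$
Since $a/Q\sim Q\sigma n$, this is at most $-\sigma n$.
\end{proof}

We shall expose part of $\Phi$ in advance. Put $r'=\lfloor m/Q^2\rfloor$. The \emph{early checks} are the $\A_1$-component of $\Phi'$ and the first $r'$ of its $r$ components in $\A_2$. The other $r-r'$ components are the \emph{late checks}. Let $\Phi_1^*:(\A_1T)^*\to\A_1^m$ be the adjoint of the restriction of $\Phi$ to $\A_1^m$.

\begin{lem}\label{l:G}
For a small constant $c_0>0$, the following event $\G$ has probability $1-o(1)$:
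\begin{enumerate}
\item[(i)] each non-zero word of $(\A')^m$ killed by the early checks has weight at least $n/Q^3$;
\item[(ii)] $|\Phi_1^*(\chi)+w|\ge c_0n$ for all $\chi\ne0$ and all $w\in\A_0^m$.
\end{enumerate}
This event does not depend on the late checks.
\end{lem}
\begin{proof}
A word whose $m$ entries generate a right ideal of dimension $p$ is killed by the early checks with probability at most $2^{-r'p}$. By \eqref{e:count}, part (i) fails with probability at most
$\sum_{p\ge1}(2M)^p2^{mp\,h_2(2Q^{-3})-r'p}=o(1)$.

Let $I\subset\A_1$ be an ideal of dimension $p\geq1$. At most $2^{(1-c)mp}$ vectors $\chi$ have non-zero components in exactly the simple factors of $I$. For each of them, $\Phi_1^*(\chi)$ is uniform in $I^m$. By \eqref{e:count} for $I\oplus\A_0$, it violates (ii) with probability at most $2^{2mp\,h_2(2c_0)-mp}$. Take $c_0$ small and sum over $I$.
\end{proof}

\section{Moments comparison for cosets}\label{s:mom}

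For $v\in\F^j\setminus\{0\}$, put $\X_v=\iota_1(v)+(\A')^m$. A word $x\in\X_v$ is \emph{bad at} $u\in\U$ if
$$
\Phi'(x)=0\quad\text{and}\quad|x|+|\phi(x)+u|+|\iota_0(v)|<d .
$$
We shall show that the set of points at which some word is bad is highly uniform. Recall that $j=2^s$, and that the Gowers norm \cite{Gow} of $g:\U\to\mathbb R$ is given by
$$
\|g\|_{U^s}^{\,j}=\E_{u_0,\dots,u_s\in\U}\prod_{\omega\in\{0,1\}^s}g(u_0+\omega_1u_1+\dots+\omega_su_s).
$$
For $s\ge2$ this is a norm, and it is unchanged by multiplication by a character.

\begin{prop}\label{p:unif}
There is a realization of $\Phi$ and $\iota$ for which all non-zero words \eqref{e:code} with $v=0$ have weight at least $d$, and the following holds. For each $v\ne0$ there are a set $S_v\subset\U$, a function $\mu_v:\U\to[0,\infty)$ with maximum $\bar\mu_v$, and a number $e_v\ge0$ such that:
\begin{enumerate}
\item[(a)] $\sum_v\PP_u\{u\notin S_v,\text{ and some word of $\X_v$ is bad at $u$}\}\le2^{-2j^2}$;
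\item[(b)] $\sum_v\bar\mu_v\le j^2/1000$, \ $\max_v\bar\mu_v\le2^{-j/4}$, \ and $\sum_ve_v\le2^{-j/2}$;
\item[(c)] $g_v^--e_v\le\one_{S_v}-\mu_v\le g_v^+$ for some functions with $\|g_v^\pm\|_{U^s}\le2^{-3j^2}$.
\end{enumerate}
\end{prop}

Before proving the proposition we need three lemmas, in which $v$ and $\iota$ are fixed. The \emph{increments} of a sequence $x^1,\dots,x^l\in\X_v$ are
$$
p_i=\dim\sum_{i'\le i}\A'x^{i'}-\dim\sum_{i'<i}\A'x^{i'},
$$
and its \emph{corank} is $\sum_i(M-1-p_i)$. The sequence is \emph{regular} if all $p_i>\gamma M$. It is \emph{nearly free} if
$$
\dim\sum_{i\le l}\A_2x^i\ge l\dim\A_2-\gamma M .
$$
The last property passes to subsequences and is unchanged by reordering or by replacing $x^i$ with $gx^i$. A nearly free sequence is regular, and its words lie in distinct $G$-orbits. These orbits have size $M$, since $\dim\A_2(1+g)>\gamma M$ for $g\neq1$.

\begin{lem}\label{l:step}
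Let $l\le6j$ and $u_1,\dots,u_l\in\U$. Summing over the regular sequences in which each $x^i$ is bad at $u_i$, we have
$$
\E\sum2^{\sigma\gamma m\cdot{\rm corank}/3}\le2^{-0.8jl}.
$$
Further, given the values of $\Phi$ on fewer than $6j$ fixed words, the expected number of all words bad at a given point is at most $2^{7jM}$.
\end{lem}
\begin{proof}
Fix $x^1,\dots,x^{l-1}$ and condition on the restriction of $\Phi$ to $B=\sum_{i<l}\A'x^i$. We classify the next word $x$ by the left ideal $J=\{\lambda\in\A':\lambda x\in B\}$. For each $J$, choose complementary idempotents $e,f$ of $\A'$ with $J=\A'f$, and put $I=e\A'$. The increment is $p=\dim I$, and $\dim J=\bar p$.

We have $x=\iota_1(v)+fx+ex$, where $ex\in I^m$, and $fx\in fB$ takes at most $2^{6j\bar p}$ values. The module $\A'ex$ is isomorphic to $\A'e$ and meets $B$ trivially. By semisimplicity, $\Phi(ex)$ is conditionally uniform in $eT=IT$. Hence the expected number of bad words with this $J$ is at most
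\begin{equation}\label{e:step}
2^{(l-1)\bar p}\,\mathcal N(I).
\end{equation}
Summing over all $J$ gives the second assertion. If $p>\gamma M$, then $\min(p,\bar p)\ge\gamma\bar p$. By Proposition~\ref{p:first}, one regular step therefore contributes to the weighted sum a factor of at most
$$
2^{-0.9j}+\sum_{\bar p\ge1}\big(2M\cdot2^{6j-2\sigma\gamma m/3}\big)^{\bar p}\le2^{-0.8j}.
$$
The first assertion follows by induction.
\end{proof}

Call $x$ \emph{typical at $u$} if it is bad at $u$, is nearly free as a one-term sequence, and its \emph{level} $t=|\phi(x)+u|$ satisfies
\begin{equation}\label{e:win}
\delta n_2/2\le t\le(1+2\delta)n_2/4,\qquad|x|+t\ge d-n_2 .
\end{equation}
Levels are even. Both the level and the property of being typical are $G$-invariant, and a typical word satisfies $d-2n_2\le|x|<d$.

Let $u_1,\dots,u_{2j}$ be pairwise independent uniform points of $\U$, jointly independent of $\Phi$. Let $\Pi$ be the set of pairs $(i,Gx)$ such that $x$ is typical at $u_i$. A subset of $\Pi$ is nearly free if a sequence of representatives is. Put $\sigma_1=Q^{-113}$.

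\begin{lem}\label{l:dep}
Let $X'$ be the number of pairs $(A,o)$ such that $A\subset\Pi$ is nearly free, $|A|<6j$, $o\in\Pi$, and $A\cup\{o\}$ is not nearly free. Then $\E\one_\G X'\le2^{-\sigma_1n}$.
\end{lem}
\begin{proof}
Represent $A$ by $x^1,\dots,x^l$ and $o$ by $x$. We fix $l$ and the indices of the points attached to these words, at the negligible cost of a factor $2^{O(j\log j)}$.

Suppose that $x$ lies in the orbit of a word of $A$, which we may take to be $x^1$. Then $x^1$ is typical at two points with different indices. For any fixed $y$, Hoeffding's inequality gives $\PP_u\{|y+u|\le(1+2\delta)n_2/4\}\le2e^{-ca}$. By pairwise independence and the conditional estimates in the proof of Lemma~\ref{l:step}, this case contributes at most $2e^{-ca}$.

If $x^1,\dots,x^l,x$ is regular, then its corank exceeds $\gamma M$. By Lemma~\ref{l:step}, this case and the case when $x^1,\dots,x^l$ has corank exceeding $\gamma M$ contribute together at most $2^{1+7jM-\sigma\gamma^2n_1/3}\le2^{-2\sigma_1n}$.

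In the remaining case, $x^1,\dots,x^l$ has corank at most $\gamma M$, the increment of $x$ is at most $\gamma M$, and $x$ is in a new orbit. Let $\mathcal B(y)=\theta^{|y|}(1+\theta)^{-n_1}$ be the Bernoulli$(\delta)$ measure on $\A^m$. The vector $(\Phi(x^i))_i$ is uniform on a subspace of $T^l$ of codimension at most $\gamma n$. By \eqref{e:Y} and \eqref{e:T}, the probability that all $x^i$ are bad at their points is at most
$$
2^{\gamma n}\prod_i2^{-\dim T}\theta^{|x^i|-d}W_Y(\theta)\le2^{\gamma n}\prod_i2^m\mathcal B(x^i)\le2^{2\gamma n}\prod_i\mathcal B(x^i).
$$
Moreover,
\begin{equation}\label{e:span}
x=\sum_ib_ix^i+w,\qquad b_i\in\A,\quad w\in(I\oplus\A_0)^m,\quad\dim I\le\gamma M,
\end{equation}
and there are at most $2^{2\gamma n}$ choices of $(b_i)$, $I$ and $w$. Fix one, and let the $x^i$ be independent with law $\mathcal B$. On $\G$, any configuration that we count satisfies the following conditions:
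\begin{itemize}
\item $d-2n_2\le|x^i|<d$ for all $i$, and $|x|<d$;
\item $x$ is nearly free;
\item $|x+gx^i|\ge n/Q^3$ for all $g$ and $i$, by Lemma~\ref{l:G}(i).
\end{itemize}
It suffices to show that these hold with probability at most $2^{-5\gamma n}$. Let $\rho_0$ be a small constant and $\eta=1/\log^2n$.

\emph{Case 1: $\dim b_i\A\le\rho_0M$ for all $i$.} Put $I_i=b_1\A+\dots+b_i\A$. Since $x$ is nearly free, $\dim I_l\ge(1-2/Q)M$. The right ideal $\{y:b_iy\in I_{i-1}\}$ has codimension $\dim(I_i/I_{i-1})\le\rho_0M$. By \eqref{e:dual}, for small $\rho_0$ each of its cosets has Bernoulli measure at most $2^{-(1+h)\dim(I_i/I_{i-1})/2}$. Exposing $x^l,\dots,x^1$ in this order, we find that $x$ takes any given value with probability at most $2^{-(1+h)m\dim I_l/2}$. There are at most $2^{hn'}$ values of weight less than $d$, so the probability is at most $2^{-cn}$.

\emph{Case 2: for some $i$, $\dim b_i\A>\rho_0M$ and $\dim(b_i+g)\A>\eta M$ for all $g$.} Condition on the other words. By Corollary~\ref{c:pair}, at most $\theta^{-d}(1+\theta)^{n_1}\exp(-c\eta^{14}n_1)$ values of $x^i$ have $|x^i|,|x|<d$. Each admissible value has probability at most $\theta^{d-2n_2}(1+\theta)^{-n_1}$. The total is at most $\exp(-c\eta^{14}n)$.

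\emph{Case 3: $\dim(b_i+g)\A\le\eta M$ for some $i$ and $g$.} Condition on the other words. Then $y=x+gx^i$ lies in a fixed coset of $((b_i+g)\A)^m$. By \eqref{e:count}, this coset has at most $2^{2\eta t\log n}$ words of weight $t\ge n/Q^3$. For each of them, our conditions force $gx^i$ to have at least $t/2-n_2$ ones on the support of $y$. This has probability at most $e^{-ct}$. Summing over $t$ gives at most $\exp(-cn/Q^3)$.

All three bounds are smaller than $2^{-5\gamma n}$.
\end{proof}

For even $t$ in the range \eqref{e:win}, put
$$
\rho_t(u)=\frac{|\{y\in u+Y:|y|=t\}|}{2^{1-a}\binom{n_2}t},\qquad u\in\U .
$$
Expand the $a$ parity conditions in characters. The zero vector and the all-ones vector together contribute $1$. By Lemma~\ref{l:kr}, the other coefficients have absolute sum at most $(n+1)((1+\zeta^N)^a-1)=o(1)$. Hence
\begin{equation}\label{e:rho}
1/2\le\rho_t\le2,\qquad\|\rho_tg\|_{U^s}\le2\|g\|_{U^s}\quad\text{for every }g .
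\end{equation}
After division by $\rho_t$, the moments hardly depend on the points.

\begin{lem}\label{l:swap}
Fix $l\le2j$, levels $t_1,\dots,t_l$ and points $u_1,\dots,u_l$. Let $K$ be $\prod_i\rho_{t_i}(u_i)^{-1}$ times the number of nearly free sequences in which each $x^i$ is typical at $u_i$ with level $t_i$. Changing one of the points changes $\E\one_\G K$ by at most $2^{-\sigma_1n}$.
\end{lem}
\begin{proof}
We may change the last point; write $u=u_l$ and $t=t_l$. Condition on $\phi$ and the early checks, so that $\G$ holds. Fix a nearly free sequence $x^1,\dots,x^{l-1}$ and condition on its passing the late checks. Put $B=\sum_{i<l}\A_2x^i$ and $J(x)=\{\lambda\in\A_2:\lambda x\in B\}$.

A further word $x$ passes the late checks with probability $(|J(x)|/|\A_2|)^{r-r'}$. The extended sequence is nearly free exactly when $\dim J(x)\le p_0$, for a number $p_0\le\gamma M$ determined by the previous words. We replace the resulting weight of $x$ by
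$$
|\A_2|^{-(r-r')}\sum_{\lambda}\one_{\{J_\lambda x\subset B\}},
$$
where $\lambda$ ranges over the tuples in $\A_2^{r-r'}$ generating a left ideal $J_\lambda$ of dimension at most $p_0$. There are at most $2^{M+\gamma n}$ such tuples.

The new weight is correct when $\dim J(x)\le p_0$, and never exceeds the probability of passing. By Lemma~\ref{l:step}, the added regular sequences have total expected weight at most $2^{-\sigma\gamma^2n_1/3}$. The other added words have the form \eqref{e:span}. There are at most $2^{2\gamma n}$ of them, each of new weight at most $2^{-cn}$. So the replacement is negligible.

Fix $\lambda$. Let $\mathcal V$ be the affine space of words $x\in\X_v$ which pass the early checks and satisfy $J_\lambda x\subset B$. We have to sum, over $x\in\mathcal V$ with $|x|$ in an interval independent of $u$, the function
$$
\frac{\one_{\{|\phi(x)+u|=t\}}}{\rho_t(u)}=\frac{2^{1-a}\binom{n_2}t}{|Y|}\sum_{\chi\in Y^*}\kappa_\chi(u)(-1)^{\chi(\phi(x))},\qquad\kappa_0=1,\quad|\kappa_\chi|\le1 .
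$$
The term $\chi=0$ does not depend on $u$. For $\chi\ne0$, we also expand $\one_{\mathcal V}$ over the annihilator $\mathcal V^\perp$ of its direction space. By Lemma~\ref{l:G}(ii), the map $\Phi_1^*$ is injective. Thus $|\mathcal V^\perp|\ge|\A_1T'|$, and the resulting frequencies $w\in\phi^*\chi+\mathcal V^\perp$ are all distinct.

The projection onto $F_Z^m$ is a sum of $Q$ translates, so it increases weights by a factor of at most $Q$. Applying Lemma~\ref{l:G}(ii) to the projections of $w$ and of its complement gives $\|w\|\ge c_0n/Q$.

The right annihilator of $J_\lambda$ in $\A$ has codimension at most $\gamma M$. It follows that the frequencies lie in at most $2^{r'M}$ cosets of $I^m$, where $I\supset F_Z$ is a right ideal of dimension at most $2M/Q$. By \eqref{e:W}, for any constant $\zeta<1$ the sum of $\zeta^{\|w\|/2}$ over one coset is at most $2(1+\zeta^{Q/4})^n\le4$.

Now apply Lemma~\ref{l:kr} and sum over $\lambda$. The terms with $\chi\ne0$ contribute in absolute value at most
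$$
\frac{2^{M+\gamma n}\,(n+1)\,2^{hn'}}{|\A_2|^{r-r'}\,|Y|\,|\A_1T'|}\cdot4\cdot2^{r'M}\zeta^{c_0n/(2Q)}
\le2^{O(n/Q^2)}\zeta^{c_0n/(2Q)}\le2^{-cn/Q},
$$
where we used \eqref{e:T}. Finally, the expected number of choices of $x^1,\dots,x^{l-1}$ is at most $1$, and the normalizing factors have product at most $2^{2j}$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:unif}]
Let $L=2^{\sigma_1n/(4j)}$. For fixed $v$, let $\nu(u)$ be the number of orbits typical at $u$. Let $\nu_t(u)$ count those of level $t$, and let $\nu_{t,t'}(u)$ count ordered pairs of distinct such orbits with levels $t,t'$. Define
$$
S_v=\{1\le\nu\le L\},\qquad F_t=\frac{\nu_t\one_{\{\nu\le L\}}}{\rho_t},\qquad F_{t,t'}=\frac{\nu_{t,t'}\one_{\{\nu\le L\}}}{\rho_t\rho_{t'}},
$$
$$
\mu_v=\sum_t\rho_t\,\E_uF_t,\qquad e_v=4\sum_{t,t'}\E_uF_{t,t'} .
$$

\emph{Truncation.} Consider $\Pi$ as in Lemma~\ref{l:dep}. Let $X\geq1$ be the number of its nearly free subsets of size at most $3j$, and let $\mathcal E$ be the event that all its subsets of size at most $3j$ are nearly free. Lemmas~\ref{l:step}, \ref{l:ext} and \ref{l:dep} give
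$$
\E X\le2,\qquad\E\one_{\G\setminus\mathcal E}X\le2^{6j-\sigma_1n}.
$$
Consider lists of $l\le2j$ distinct elements of $\Pi$ with prescribed indices and levels. Let $\Xi$ be their number if $\nu\le L$ at all the points involved, and zero otherwise. Let $\Xi'$ be the number of such lists which are nearly free.

On $\mathcal E\cap\{|\Pi|\le L\}$ we have $\Xi=\Xi'$. Outside $\mathcal E$ both numbers are at most $L^{2j}X$. On $\mathcal E\cap\{|\Pi|>L\}$ both are at most $|\Pi|^{2j}\le L^{-j}(3j)^{3j}X$. Consequently,
\begin{equation}\label{e:trunc}
\E\one_\G|\Xi-\Xi'|\le2^{-\sigma_1n/5},\qquad\PP(\G\cap\{|\Pi|>L\})\le2^{-\sigma_1n/5}.
\end{equation}

\emph{Part (c).} Let $F$ be one of the functions $F_t$, $F_{t,t'}$. Let $(u_\omega)$ be the $j$ vertices of a random cube, and let $(u'_\omega)$ be $j$ further independent uniform points. These $2j$ points are pairwise independent, and
$$
\|F-\E_uF\|_{U^s}^{\,j}=\E_{u,u'}\prod_\omega\big(F(u_\omega)-F(u'_\omega)\big).
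$$
Multiply by $\one_\G$, average over $\Phi$, and expand the product. By \eqref{e:trunc}, each term can be replaced with the corresponding normalized count of nearly free lists. Each list has the same number of sequences of representatives. By at most two applications of Lemma~\ref{l:swap}, terms differing only at $\omega=0$ then cancel up to $2^{1-\sigma_1n}$. Hence
$$
\E\one_\G\|F-\E_uF\|_{U^s}^{\,j}\le2^{-\sigma_1n/6}.
$$
By Markov's inequality, with probability $1-o(1)$ all these norms, for all $v,t,t'$, are at most $2^{-\sigma_1n/(7j)}\le2^{-4j^2}$. Put
$$
g_v^+=\sum_t\rho_t(F_t-\E_uF_t),\qquad g_v^-=g_v^+-\sum_{t,t'}\rho_t\rho_{t'}(F_{t,t'}-\E_uF_{t,t'}).
$$
Part (c) follows from \eqref{e:rho} and $\nu-\nu(\nu-1)\le\one_{\{\nu\ge1\}}\le\nu$.

\emph{Part (b).} By \eqref{e:rho},
$$
\bar\mu_v\le4\,\E_u\nu\one_{\{\nu\le L\}},\qquad e_v\le16\,\E_u\nu(\nu-1)\one_{\{\nu\le L\}}.
$$
Lemma~\ref{l:step} and \eqref{e:trunc}, with $l=2$, give $\E\one_\G(\bar\mu_v^2+e_v)\le C2^{-1.6j}$. Summing over $v$, we obtain the last two estimates of (b) with probability $1-o(1)$.

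For the first estimate we also average over $\iota$. The triple $(\iota_1(v),u,\iota_0(v))$ is uniform on a space of dimension $m+a-1+n_0$. If $x$ has corank zero, then $\Phi(x)$ is uniform in $T$. By \eqref{e:k}, the expected number of bad words of corank zero is thus at most $2^{1-j}\Lambda$. Typical words of positive corank contribute at most $2^{-\sigma\gamma m/3}$. Since typical orbits have size $M$, we get $\sum_v\E\nu\le3\Lambda/M$. So, with probability at least $1/2$,
$$
\sum_v\bar\mu_v\le24\Lambda/M\le j^2/1000 .
$$

\emph{Part (a).} Bad words with increment at most $\gamma M$ can be excluded at all points simultaneously. Indeed, the word $\iota_1(v)$ has weight less than $d$ with probability at most $e^{-cm}$. By the argument for \eqref{e:step} and the bound on $\mathcal N'$, the expected number of other such words with $\Phi'(x)=0$ and $|x|<d$ is at most $\sum_{p\ge1}(2M)^p2^{-\sigma mp}$. Both bounds are $o(2^{-j})$.

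We next show that the expected number of remaining non-typical bad words at a given point is $2^{-n^{1-o(1)}}$. For corank at least $\varepsilon M/Q$ this follows from Lemma~\ref{l:step}. A word of smaller corank is nearly free, so it must violate \eqref{e:win}. By Chernoff's bound, at most $2^{hn'-cn_2}$ pairs $(x,y)$ of weight less than $d$ violate \eqref{e:win} with $t=|y|$. Each relevant pair occurs with probability at most $2^{-\dim T+\varepsilon n/Q}$, and the total is at most $2^{-cn_2}$.

The event $\nu(u)>L$ is covered by \eqref{e:trunc}. Since $j^2\le n^{2/3}$, part (a) holds with probability $1-o(1)$.

Finally, the argument for \eqref{e:step} bounds the expected number of non-zero words \eqref{e:code} with $v=0$ and weight less than $d$ by $\sum_{I\ne0}\mathcal N(I)=o(1)$. All the requirements therefore hold together with positive probability.
\end{proof}

\section{Analysis of the minimal distance}\label{s:fin}

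Fix a realization given by Proposition~\ref{p:unif}, so that only $\psi$ remains random. We use the following standard form of the generalized von Neumann inequality; compare \cite{GT}.

\begin{lem}\label{l:cs}
Let $P_1,\dots,P_s$ be linear hyperplanes of $\F^j$ not containing $v$. Let $\Theta_i\in[0,1]$ depend only on the restriction of $\psi$ to $P_i$. Then for every $g:\U\to\mathbb R$,
$$
\big|\E\,g(\psi(v))\,\Theta_1\cdots\Theta_s\big|\le\|g\|_{U^s}.
$$
\end{lem}
\begin{proof}
Write $P_i=\ker f_i$, and replace $\psi$ by $\psi+\sum_if_i(\cdot)u_i$ with independent uniform $u_i\in\U$. This preserves the law of $\psi$. Now $\Theta_i$ does not depend on $u_i$, and the argument of $g$ is $\psi(v)+u_1+\dots+u_s$. Apply the Cauchy--Schwarz inequality $s$ times, the $i$-th time removing all copies of $\Theta_i$ and duplicating $u_i$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Put $\lambda=j/100$. A linear map $\pi:\F^j\to\F^{s-2}$ divides the non-zero vectors into $j/4$ \emph{cells}, according to their images. For a random $\pi$ these images are pairwise independent. By Proposition~\ref{p:unif}(b), the sum of $\bar\mu_v$ over a cell has mean at most $j/250$ and variance at most $j2^{-j/4}$. We can therefore fix $\pi$ so that each of these sums is at most $\lambda$.

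Write $\xi_v=\one_{S_v}(\psi(v))$ and $\widetilde\xi_v=\mu_v(\psi(v))$. Call a cell \emph{clean} if $\xi_v=0$ throughout it. Order the cells, starting with the one in $\ker\pi$. Fix a cell, and let $\Theta$ be the indicator that all earlier cells are clean. We claim that
\begin{equation}\label{e:cell}
\E\,\Theta\one_{\{\text{the cell is clean}\}}\ge2^{-j/20}\,\E\Theta-2^{-2j^2}.
\end{equation}

If the cell lies over $\omega\ne0$, choose a basis $f_1,\dots,f_{s-2}$ of functionals on $\F^{s-2}$ with all $f_i(\omega)=1$. The hyperplanes $\ker(f_i\pi)$ miss the cell and cover all other cells. For the first cell, $\Theta=1$ and no hyperplanes are needed.

Let $A$ be a linearly independent subset of the cell, and let $v\notin A$ be another vector of the cell. Then $A$ is covered by two hyperplanes missing $v$. Indeed, if $v$ is in the span of $A$, its expansion involves at least two elements, and we split $A$ into two parts separating them. Now let $\Theta'$ be the product of $\Theta$ and of one factor $\xi_{v'}$ or $\widetilde\xi_{v'}$ for each $v'\in A$. Lemma~\ref{l:cs} and Proposition~\ref{p:unif}(c) give
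\begin{equation}\label{e:repl}
-e_v\,\E\Theta'-2^{-3j^2}\le\E\,\Theta'(\xi_v-\widetilde\xi_v)\le2^{-3j^2}.
\end{equation}

Let $R$ be the least odd integer not less than $10\lambda$. For a subset $A$ of the cell, put $\xi_A=\prod_{v\in A}\xi_v$, and define $\widetilde\xi_A$ similarly. We have the pointwise inequality
\begin{equation}\label{e:sieve}
\one_{\{\text{the cell is clean}\}}\ge\sum_{|A|\le R}(-1)^{|A|}\xi_A-\sum_{|A|<2R}2^{|A|}\sum_{v\in{\rm span}(A)\setminus A}\xi_A\xi_v ,
\end{equation}
where $A$ ranges over linearly independent subsets of the cell and $v$ lies in the cell. If every set of at most $R$ vectors of the cell with $\xi_v=1$ is independent, this follows from Bonferroni's inequality. Otherwise the right side is non-positive by Lemma~\ref{l:ext}.

Multiply \eqref{e:sieve} by $\Theta$, take expectations, and use \eqref{e:repl} to replace the factors $\xi_v$ by $\widetilde\xi_v$ one at a time. The additive errors $2^{-3j^2}$ occur with total multiplicity at most $2^{j^2}$. Apart from these, the upper bound in \eqref{e:repl} shows that the terms containing $e_v$ contribute at most $2^{-j/2}e^\lambda\,\E\Theta$. In the same way, the second sum in \eqref{e:sieve} contributes at most
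$$
\sum_{i\ge0}2^i\,\frac{\lambda^i}{i!}\,2^i\,2^{-j/4}\,\E\Theta=e^{4\lambda}2^{-j/4}\,\E\Theta .
$$
In a dependent set, some vector lies in the span of the others. Hence the sum of $\widetilde\xi_A$ over dependent subsets of size at most $R$ is at most $2^Re^\lambda2^{-j/4}$. Bonferroni's inequality now gives, pointwise,
$$
\sum_{\substack{|A|\le R\\A\text{ independent}}}(-1)^{|A|}\widetilde\xi_A
\ge\prod_v(1-\widetilde\xi_v)-\frac{\lambda^{R+1}}{(R+1)!}-2^Re^\lambda2^{-j/4}\ge\frac12e^{-2\lambda}.
$$
Combining these estimates proves \eqref{e:cell}.

Applying \eqref{e:cell} to the $j/4$ cells in turn, we find that all of them are clean with probability at least $2^{-j^2/80}-j2^{-2j^2}$. Each $\psi(v)$ is uniform in $\U$, and this probability exceeds the bound in Proposition~\ref{p:unif}(a). So there is a map $\psi$ such that, for every $v\ne0$, no word of $\X_v$ is bad at $\psi(v)$.

For this $\psi$, every non-zero pair $(x,v)$ in \eqref{e:code} gives a word of weight at least $d$. The code therefore has dimension at least $k$. By \eqref{e:k}, its gain is at least
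$$
10^{-5}Mj^2\ge n^{4/3}Q^{-233}\ge n^{4/3}e^{-C\sqrt{\log n}} .\qedhere
$$
\end{proof}

\end{document}
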